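\documentclass{siamltex}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\nc}{\newcommand}
\nc{\bx}{{\bf x}}
\nc{\vx}{\vec{\bx}}
\nc{\ve}{\vec{\bf e}}
\nc{\vn}{\vec{\bf n}}
\nc{\vE}{\vec{\bf E}}
\nc{\EE}{{\mathbb E}}
\nc{\PP}{{\mathbb P}}
\nc{\GG}{{\mathbb G}}
\nc{\cR}{\mathcal R}
\nc{\cS}{\mathcal S}
\nc{\cT}{\mathcal T}
\nc{\cL}{\mathcal L}
\nc{\cK}{\mathcal K}
\nc{\cQ}{\mathcal Q}
\nc{\cU}{\mathcal U}
\nc{\cE}{\mathcal E}
\nc{\cF}{\mathcal F}
\nc{\cN}{\mathcal N}
\nc{\cO}{\mathcal O}
\nc{\sm}{\mathsf m}
\nc{\tr}{\operatorname{tr}}
\nc{\av}[1]{\big\langle #1\big\rangle}
\nc{\tn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\title{Diffusion and localization of electromagnetic waves in random waveguides}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the transmission of electromagnetic waves through a long
section of a rectangular waveguide filled with a weakly random
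dielectric. We start from Maxwell's equations and keep the
backscattered and the evanescent waves. In the limit of weak
fluctuations, followed by the limit of a large number $M$ of modes, we
prove that the transmission is governed by the single range scale
$\xi=\frac43M\ell$, where $\ell$ is the transport mean free path.
Between $\ell$ and $\xi$ we obtain Ohm's law and the bimodal law of
the transmission eigenvalues. On the scale $\xi$ these eigenvalues
converge to the infinite Dorokhov--Mello--Pereyra--Kumar process. At
fixed small strength of the fluctuations they decay exponentially, and
the $n$-th smallest Lyapunov exponent is asymptotic to $n/\xi$. No
statistical equivalence of the modes is assumed. It is replaced by a
theorem which says that all transmitted waves have the same
distribution of power over directions and polarizations.
\end{abstract}

\begin{keywords}
Waveguides, electromagnetic, random media, localization, transmission eigenvalues.
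\end{keywords}

\begin{AMS}
35Q61, 35R60, 60H10, 82B44
\end{AMS}

\section{Introduction}
We study the transmission of electromagnetic waves through long random
waveguides. The asymptotic theory of mode coupling was developed for
sound waves in \cite{KP} and \cite[Chapter 20]{FGPS}, and was extended
to Maxwell's equations by Alonso and Borcea \cite{AB}. They consider a
rectangular waveguide with conducting walls and fluctuations of the
permittivity of size $\epsilon$, and describe the transport of energy
at ranges of order $\epsilon^{-2}$. They use the forward scattering
approximation, in which all the power is transmitted. Backscattering,
studied for sound waves in \cite{GS}, accumulates with range and
eventually dominates. This raises the following questions: How much
power gets through a long waveguide? How is it distributed over
directions and polarizations? Can a well chosen source send its power
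through an opaque waveguide? On what range scale are the waves
localized?

The expected answers come from the physics of disordered wires
\cite{Bee}. Thouless \cite{Th} argued that the localization length is
proportional to the number of modes times the mean free path. Dorokhov
\cite{Do1} and Mello, Pereyra and Kumar \cite{MPK} proposed a diffusion
equation for the transmission eigenvalues, the DMPK equation. It
predicts Ohm's law, a bimodal law of the eigenvalues \cite{Do2},
universal conductance fluctuations \cite{MS}, and equally spaced
Lyapunov exponents. It rests on the \emph{isotropy hypothesis}, that
the law of the scattering matrix of a thin slice is invariant under
unitary mixing of the modes. This is false in a waveguide, where the
coupling depends on direction and polarization and diverges near
cutoff. Formal arguments that the predictions survive without the
hypothesis are given in \cite{MT,CB,Naz,GG}.

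The closest rigorous work is by Bachmann, Butz and De Roeck
\cite{BD,BBD}. They prove Ohm's law for the DMPK equation, and study a
weak disorder limit of the Anderson model, in a scaling where all the
modes have the same speed. In the time reversal invariant case their
limit is not the DMPK process, and they ask whether the difference
disappears for many modes. Schulz-Baldes \cite{SB} proved a weak
disorder lower bound of the order predicted by Thouless for the
smallest Lyapunov exponent of the Anderson strip. Equal spacing of the
exponents is derived in \cite{RS} from an unproved random phase
property. Recent results on conductance fluctuations \cite{WW} and
localization lengths \cite{Dr,Yin,Gr} concern models with unitarily or
orthogonally invariant disorder.

Here we derive the predictions from Maxwell's equations, with their
exact constants. Let $M$ be the number of propagating modes, $\ell$
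the transport mean free path (\ref{eq:ell}) and $\xi=\frac43M\ell$. Let
$T_1\ge T_2\ge\ldots$ be the transmission eigenvalues of a random
section of length $z=Z/\epsilon^2$. We prove the following.
\begin{enumerate}
\item For $Z\gg\ell$ the distribution of the transmitted power over
directions and polarizations does not depend on the source, and is
given by an explicit formula in terms of the reflection matrix (Theorem
\ref{thm:profile}).
\item For $\ell\ll Z\ll\xi$ we have $\sum T_n\sim\xi/Z$, and the $T_n$
have the density $\xi/(2ZT\sqrt{1-T})$ (Theorem \ref{thm:ohm}).
\item For $Z=\tau\xi$ the $T_n$ converge to a process in $\tau$ with
no parameters, the DMPK process with infinitely many channels (Theorem
\ref{thm:dmpk}).
\item For fixed small $\epsilon$ and $z\to\infty$ we have
$T_n=e^{-2\gamma_nz+o(z)}$ almost surely, with
$\gamma_n\sim n\epsilon^2/\xi$ (Theorem \ref{thm:loc}).
\end{enumerate}
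In all four statements the limit $\epsilon\to0$ is taken before
$M\to\infty$. We do not quantify how small $\epsilon$ must be in terms
of $M$.

The proofs use a separation of scales. The power in a transmitted wave
is redistributed among the modes on the scale $\ell$, whereas the
transmission eigenvalues of a long section change much more slowly. We
show that the redistribution leads to one common profile, and that this
closes the equations for the eigenvalues. The constant in $\xi$ comes
from a stochastic version of the $K$-integral of radiative transfer
\cite{Ch}.

The paper is organized as follows. Section \ref{sect:setup} gives the
setup. In section \ref{sect:diff} we eliminate the evanescent waves and
take the limit $\epsilon\to0$. Section \ref{sect:transp} analyzes the
transport of energy for many modes. The main results are stated and
proved in section \ref{sect:main} and summarized in section
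\ref{sect:summary}. Three appendices contain the supporting proofs.

\section{Setup}
\label{sect:setup}
The waveguide has cross-section $\Omega=(0,L_1)\times(0,L_2)$ and we
write $\vx=(\bx,z)$. The wavenumber $k$ is fixed. When the random
section is $(z_0,z_1)$, the electric field satisfies
\begin{equation}
\vec\nabla\times\vec\nabla\times\vE=
k^2\big[1+\epsilon\nu(\vx)1_{(z_0,z_1)}(z)\big]\vE
\quad\mbox{in }\Omega\times\mathbb R,
\label{eq:max}
\end{equation}
and its tangential components vanish at the walls. We consider weak
solutions whose $L^2$ norms over unit range intervals are bounded.

\subsection{Model of the fluctuations}
We assume that $\nu$ is a real, measurable, stationary random field on
$\mathbb R^3$ with zero mean and $|\nu|\le1$. Its restrictions to
$\{z\le y\}$ and $\{z\ge y+\rho\}$ are independent for some $\rho$. Its
covariance $\cR(\vx)$ depends only on $|\vx|$, and
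$\widehat\cR(\vec{\bf q})=\int\cR(\vx)e^{i\vec{\bf q}\cdot\vx}d\vx$ is
positive for $|\vec{\bf q}|\le2k$. The transport mean free path, in
units of $\epsilon^{-2}$, is defined by
\begin{equation}
\frac1\ell=\frac{k^4}{16\pi^2}\int_{S^2}\widehat\cR\big(k(\vn-\vn')\big)\,
\frac{1+(\vn\cdot\vn')^2}{2}\,(1-\vn\cdot\vn')\,d\vn ,
\qquad \vn'\in S^2.
\label{eq:ell}
\end{equation}

\subsection{The waveguide modes}
For a pair $j=(j_1,j_2)\ne0$ of nonnegative integers let
$\lambda_j=(\pi j_1/L_1)^2+(\pi j_2/L_2)^2$. With
$c_a=\cos(\pi j_ax_a/L_a)$ and $s_a=\sin(\pi j_ax_a/L_a)$, let
$\phi_{j,1},\phi_{j,2},\phi_{j,3}$ be the functions $c_1s_2$, $s_1c_2$,
$is_1s_2$, normalized in $L^2(\Omega)$ when they are not zero. The
nonzero $\phi_{j,a}\ve_a$ form an orthonormal basis of
$L^2(\Omega;\mathbb C^3)$.

There are $N$ pairs with $\lambda_j<k^2$, which we number from $1$ to
$N$. For these let
\[
\mu_j=\sqrt{1-\lambda_j/k^2},\quad \beta_j=k\mu_j,\quad w_j=1/\mu_j,\quad
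\vn_j=\Big(\frac{\pi j_1}{kL_1},\frac{\pi j_2}{kL_2},\mu_j\Big).
\]
If $j_1j_2\ne0$, let $U_j$ be a real $3\times2$ matrix whose columns
are an orthonormal basis of $\vn_j^\perp$, for instance the transverse
electric and magnetic polarizations. Let $U_j=\ve_1$ if $j_1=0$ and
$U_j=\ve_2$ if $j_2=0$. Set
$E_j={\rm diag}(\phi_{j,1},\phi_{j,2},\phi_{j,3})U_j$. The propagating
waves in the ideal waveguide are
\begin{equation}
\cE(z)\psi=\sum_{j=1}^N\sqrt{w_j}\,\big(E_j{\bf a}_je^{i\beta_jz}
+\overline{E_j}\,{\bf b}_je^{-i\beta_jz}\big),\qquad
\psi=({\bf a},{\bf b})\in\mathbb C^{2M}.
\label{eq:synth}
\end{equation}
Here $M\sim2N\sim k^2|\Omega|/(2\pi)$. Matrices of size $M$ are divided
into blocks indexed by $j,l\le N$, and $\mu$, $w$ are the diagonal
matrices with blocks $\mu_jI$, $w_jI$. We define
\[
\chi=\ell\mu,\qquad \xi=\tfrac43M\ell\sim2\tr\chi .
\]

The limit $N\to\infty$ is taken along cross-sections with fixed ratio
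$L_1/L_2$, such that no $\lambda_j$ equals $k^2$, the numbers
$\beta_1,\ldots,\beta_N$ are rationally independent, and
\begin{equation}
\tr w^{5/3}\le CN .
\label{eq:cutoff}
\end{equation}
If $(L_1/L_2)^2$ is irrational, these conditions hold for $L_1$ in a
set of density one. Indeed, the $\mu_j$ are algebraic functions of
$L_1$ with distinct branch points, so rational relations occur for
countably many $L_1$. The average over $L_1\in[L,2L]$ of
$N^{-1}\sum_{\mu_j<\theta}\mu_j^{-5/3}$ is $O(\theta^{1/3})$, and the
remaining terms form a Riemann sum with limit at most $6$.

\subsection{The transmission eigenvalues}
Far from the random section a solution of (\ref{eq:max}) has the form
(\ref{eq:synth}), with amplitudes $\psi_-$ on the left and $\psi_+$ on
the right. By Lemma \ref{lem:closed} below,
$\psi_+=P^\epsilon(z_1,z_0)\psi_-$, with a propagator in the group
\[
\GG=\Big\{P=\begin{pmatrix}P_1&P_2\\ \overline{P_2}&\overline{P_1}\end{pmatrix}:
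\ P^\star\Sigma P=\Sigma\Big\},\qquad \Sigma={\rm diag}(I,-I).
\]
The transmission matrix and the reflection matrices from the right and
from the left are
\[
t=\overline{P_1}^{\,-T},\qquad R=P_2\overline{P_1}^{\,-1},\qquad
r=-\overline{P_1}^{\,-1}\overline{P_2}.
\]
The matrices $R$, $r$ are symmetric, $T:=tt^\star=I-RR^\star$ and
$G:=t^\star t=I-r^\star r$. The eigenvalues $1\ge T_1\ge\ldots\ge T_M>0$
of $T$ are the transmission eigenvalues, and $g=\tr T$ is the
conductance. We set $T_n=0$ for $n>M$. If $T_n={\rm sech}^2x_n$, the
singular values of $P$ are $e^{\pm x_n}$. We write $t^\epsilon(z)$,
$R^\epsilon(z)$, $T_n^\epsilon(z)$ for the quantities associated with
$P^\epsilon(z)=P^\epsilon(z,0)$.

\section{The diffusion limit}
\label{sect:diff}
This section follows the scheme of \cite[Sections 5 and 6]{AB}, without
the forward scattering approximation. We need estimates that are
uniform in the length of the random section, so we give complete
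proofs, in appendices \ref{ap:diff} and \ref{ap:coef}.

\subsection{The propagator}
In this subsection $\Omega$ is fixed and the constants may depend on
it. Evanescent waves couple adjacent random sections, so their
propagators do not multiply exactly. The next lemma controls the error.

\begin{lemma}
\label{lem:closed}
For small $\epsilon$, the propagator $P^\epsilon(z_1,z_0)\in\GG$ is
well defined for every realization of $\nu$. It equals $I+O(\epsilon)$
for bounded $z_1-z_0$, and uniformly in $\nu$ and $z_0<y<z_1$,
\begin{equation}
P^\epsilon(z_1,z_0)=P^\epsilon(z_1,y)\big[I+O(\epsilon^2)\big]P^\epsilon(y,z_0).
\label{eq:mult}
\end{equation}
\end{lemma}

Let $\cN_\omega(\bx,Z)$, for $\omega\ge0$, be independent Brownian
fields with covariance
\[
\EE\big[\cN_\omega(\bx,Z)\overline{\cN_\omega(\bx',Z')}\big]=
\min(Z,Z')\int\cR(\bx-\bx',z)e^{i\omega z}dz .
\]
They are real for $\omega=0$ and circular complex otherwise, and
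$\cN_{-\omega}=\overline{\cN_\omega}$. Define the Hermitian matrix
$A(Z)$ and the symmetric matrix $B(Z)$ by
\[
A_{jl}=\frac k2\sqrt{w_jw_l}\int_\Omega\cN_{\beta_l-\beta_j}E_j^\star E_l\,d\bx,
\qquad
B_{jl}=\frac{ik}2\sqrt{w_jw_l}\int_\Omega\cN_{-\beta_l-\beta_j}E_j^\star\overline{E_l}\,d\bx .
\]
The blocks $A_{jl}$ with $j<l$ and $B_{jl}$ with $j\le l$ are circular.
They are independent of each other and of the family $(A_{jj})$. We
denote by $\av{\cdot}$ the average over $A=A(1)$ and $B=B(1)$ with all
other quantities held fixed.

\begin{proposition}
\label{prop:diff}
As $\epsilon\to0$, the process $P^\epsilon(Z/\epsilon^2)$ converges in
law to the solution of
\begin{equation}
dP=\begin{pmatrix}i\,dA+D\,dZ&dB\\ d\overline B&-i\,d\overline A+\overline D\,dZ\end{pmatrix}P,
\qquad P(0)=I,
\label{eq:P}
\end{equation}
where $D=i\kappa-\frac12\av{A^2}+\frac12\av{B\overline B}$ and $\kappa$
is a constant block diagonal Hermitian matrix. The fourth moment of
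$\log\|P^\epsilon(Z/\epsilon^2)\|$ is bounded uniformly in $\epsilon$,
for bounded $Z$.
\end{proposition}

The matrix $\kappa$ contains the effect of the evanescent waves. None
of the estimates below depends on it.

\subsection{The coupling coefficients}
From now on $N$ is large, and the constants $C,c>0$ do not depend on
$N$. We write $(u,v)=\tr u^\star v$, $|v|^2=(v,v)$ and
$|v|_w^2=(v,wv)$ for matrices with $M$ rows. The operator and trace
norms are $\|\cdot\|$ and $\|\cdot\|_1$. Let $\Pi$ be the projection on
block diagonal matrices. For block diagonal $X$ let $\|X\|_w=\|wX\|_1$
and
\[
(\cS X)_j=\sum_l\av{A_{jl}X_lA_{lj}},\qquad
(\cT X)_j={\sum_l}'\av{\overline{B_{jl}}X_lB_{lj}},\qquad
\Lambda=\av{A^2+B\overline B}.
\]
The prime means that the term $l=j$ has weight $1/2$. Let $\cO$ be the
set of $j$ such that all components of $\vn_j$ are at least $1/2$. It
has at least $cN$ elements.

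\begin{lemma}
\label{lem:coef}
(i) We have $\av{\|A_{jl}\|^2+\|B_{jl}\|^2}\le Cw_jw_l/N$. For any
matrices $Y$, $v$ and $f\ge0$,
\begin{align}
\av{|\tr YA|^2+|\tr YB|^2}&\le CN^{-1}\|w^{1/2}Yw^{1/2}\|_1^2,\label{eq:up1}\\
\av{(Av,fAv)+(\overline Bv,f\overline Bv)}&\le CN^{-1}\tr(wf)\,|v|_w^2 .\label{eq:up2}
\end{align}
(ii) We have $cw\le\Lambda\le Cw$. For block diagonal $X\ge0$ and $j\in\cO$,
\[
\tr(\cS X)_j\ge cN^{-1}\|X\|_w,\qquad (\cS X)_j\ge cN^{-1}\tr(1_\cO X)\,I .
\]
(iii) For any matrix $v$, $\av{|v^T\overline Bv|^2}\ge cN^{-1}|v|_w^4$.\\
(iv) As $N\to\infty$,
$\big\|w^{-1}(\Lambda\chi-\cS\chi+\overline{\cT\chi}-I)\big\|\to0$.
\end{lemma}

\subsection{The reflection and transmission matrices}
We consider (\ref{eq:P}) in two configurations. In the \emph{open} one
$R(0)=0$. In the \emph{closed} one $R(0)$ is symmetric and unitary,
which models a mirror at $Z=0$. In both cases let
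\begin{equation}
t=\big(\overline{P_2}R(0)+\overline{P_1}\big)^{-T},\qquad
R=\big(P_1R(0)+P_2\big)t^T,
\label{eq:action}
\end{equation}
and $T=I-RR^\star$, $g=\tr T$. The matrix $R$ is symmetric. It is
unitary in the closed configuration, where $T=0$. With
$Q=i\kappa-\Lambda/2$ and $dH=i\,dA-R\,d\overline B$, It\^o's formula gives
\begin{align}
dt&=(dH+Q\,dZ)\,t,\label{eq:t}\\
dR&=(dH+Q\,dZ)R+dB+iR\,d\overline A+\big(RQ^T-\av{AR\overline A}\big)dZ,\label{eq:R}
\end{align}
and in the open configuration
\begin{equation}
dr=-t^Td\overline B\,t .
\label{eq:r}
\end{equation}

A \emph{wave} starting at range $y$ is a matrix process
$v(Z)=t(Z)v_0$, $Z\ge y$, where $v_0$ is known at range $y$. It solves
(\ref{eq:t}). For two waves the drift of $(u,v)$ is
$-\av{(\overline Bu,\overline T\,\overline Bv)}$, so $|v|^2$ is a
supermartingale. By (\ref{eq:cutoff}) and H\"older's inequality,
\begin{equation}
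\eta:=(\|w\|/N)^{1/2}\le CN^{-1/5},\qquad N^{-1}\tr(wT)\le C(g/N)^{2/5}.
\label{eq:eta}
\end{equation}

In the open configuration $g=|t|^2$ has drift
$-\av{|t^T\overline Bt|^2}\le-c|t|_w^4/N$, its bracket has density at
most $C|t|_w^4/N$, and $|t|_w^2\ge g$. Hence, for a large constant $K$,
the drift of $(K+g)^q$ is at most $N^{-1}[C-c(K+g)^{q+1}]$. Jensen's
inequality gives
\begin{equation}
\EE\,g(Z)\le CN/Z,\qquad \EE\,g(Z)^q\le C_q(1+N/Z)^q .
\label{eq:gmom}
\end{equation}
In particular $\sup_{Z\ge y}g(Z)/N\to0$ in probability as $y\to\infty$,
uniformly in $N$.

\section{Transport of energy}
\label{sect:transp}
The matrix $\Pi(vv^\star)$ describes the power and the polarization of
a wave in each direction. We show that it becomes proportional to
\begin{equation}
p(Z)=\xi^{-1}\,\Pi\big(\chi+R\chi R^\star\big).
\label{eq:p}
\end{equation}
Note that $\chi/\xi\le p\le C/N$ and $\tr p=1+o(1)+O(g/N)$. We then use
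this fact to close the equations for the moments of $T$.

\subsection{The transport equation}
For block diagonal $X$ define
\[
\cQ X=QX+XQ^\star,\qquad \cK_ZX=\cS X+\Pi\big(R\,(\cT X)R^\star\big),\qquad
\cL_Z=\cQ+\cK_Z .
\]
The operator $\cK_Z$ is positive. Its two terms describe forward
scattering, and backscattering followed by reflection from the section
$(0,Z)$.

\begin{lemma}
\label{lem:transp}
Let $X=\Pi(vv^\star)$ for a wave $v$, or let $X=p$. For Hermitian block
diagonal $f$,
\begin{equation}
d\tr(fX)=\big[\tr\big(f(\cL_ZX+\sigma)\big)+e(f)\big]dZ+d\sm(f),
\label{eq:transp}
\end{equation}
where $e(f)$ and the local martingale $\sm(f)$ are linear in $f$, and
\[
|e(f)|\le C\eta\|f\|\,\|X\|_w,\qquad
d[\sm(f)]\le C\eta^2\|f\|\,\|w^{-1}f\|\,\|X\|_w^2\,dZ .
\]
The source $\sigma$ vanishes for a wave, and
$\|\sigma\|_1\le o(1)+Cg/N$ for $X=p$.
\end{lemma}

\begin{proof}
For two waves, (\ref{eq:up1}) and $\|R\|\le1$ bound the density of the
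bracket of $(u,fv)$ by
\begin{equation}
C\eta^2\big(|fu|^2|v|_w^2+|fv|^2|u|_w^2\big).
\label{eq:bracket}
\end{equation}
This gives the bound on $\sm(f)$. The It\^o terms in $d(v,fv)$ are
$\av{(Av,fAv)}=\tr(f\cS X)$ and
$\tr\big(R^\star fR\av{\overline Bvv^\star B}\big)$. The $(j,l)$ block of
$\av{\overline Bvv^\star B}-\cT X$ has norm at most
$Cw_jw_l|v_j||v_l|/N$. By the Cauchy--Schwarz inequality,
\[
|e(f)|\le CN^{-1}|w^{1/2}R^\star fRw^{1/2}|\,|v|_w^2
\le CN^{-1}(\|w\|\tr w)^{1/2}\|f\|\,|v|_w^2 .
\]
This proves the lemma for waves.

Now let $X'=\Pi(R\chi R^\star)$. The first term in (\ref{eq:R}) is
treated as above, with $v=R\chi^{1/2}$. The other terms add martingales
to $\tr(fX')$ whose brackets have density at most $CN\|f\|^2$, by
(\ref{eq:up1}) and $w\chi=\ell I$. They also add the drift
\begin{equation}
\av{B\chi\overline B}+\Pi\big(R\,\overline{(\cS\chi-\Lambda\chi)}\,R^\star\big)
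\label{eq:extra}
\end{equation}
to $X'$, and two more drift terms to $\tr(fX')$, which contain
$\av{AR\overline A}$ and $\av{AR\chi\overline A}$. Since
\[
\big\|\av{AY\overline A}_{jl}\big\|\le CN^{-1}w_jw_l\big(\|Y_{jl}\|+\|Y_{lj}\|\big),
\]
these two terms are at most
$CN^{-1}\|f\|\sum_{j,l}w_j\|R_{jl}\|^2\le C\|f\|$. After division by
$\xi$ all these errors obey the stated bounds, because $\|p\|_w\ge c$.

By Lemma \ref{lem:coef}(iv), up to errors $o(N)$ in trace norm,
(\ref{eq:extra}) equals
$\overline{\cT\chi}+\Pi\big(R(\cT\chi-I)R^\star\big)$, while $\cL_Z\chi$
equals $\overline{\cT\chi}-I+\Pi\big(R(\cT\chi)R^\star\big)$. The
difference is $\Pi T$, which gives the bound on $\sigma$.
\end{proof}

Define the symmetric bilinear form and the random rate
\[
\mathfrak s(X,X')=\tr\big(X'^{\,T}\cT X\big),\qquad
\vartheta(Z)=\xi\,\mathfrak s(p,p)\in[0,C].
\]
We will see that the transmission eigenvalues evolve at the rate
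$\vartheta/\xi$. The next lemma identifies this rate.

\begin{lemma}
\label{lem:clock}
If $Z_N\to\infty$, then $Z_N^{-1}\int_0^{Z_N}\vartheta\,dZ\to1$ in
$L^1(\PP)$, uniformly in $R(0)$.
\end{lemma}

\begin{proof}
The matrix $\chi$ commutes with $\kappa$, and
$(R\chi R^\star)^T=R^\star\chi R$. By Lemma \ref{lem:coef}(iv),
\[
\tr(\chi\cL_Zp)=\tr\big[(\chi+R^\star\chi R)\cT p\big]-\tr p+o(1)
=\vartheta-1+o(1)+O(g/N).
\]
Integrate (\ref{eq:transp}) with $X=p$ and $f=\chi$. The left side is
bounded, the martingale has variance at most $C\eta^2Z_N$, and
$\EE\,g/N\le C/(1+Z)$.
\end{proof}

\subsection{The modes near cutoff}
The rates $w_j$ are unbounded, so we must show that little power
resides near cutoff. H\"older's inequality gives
$\tr(wR^\star w^{2/3}R)\le\tr w^{5/3}$. By (\ref{eq:up2}) and
$\Lambda\ge cw$, every wave satisfies
\begin{equation}
\mbox{drift of }(v,w^{2/3}v)\le-c\,(v,w^{5/3}v)+C|v|^2 .
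\label{eq:lyap}
\end{equation}
In the same way, for block diagonal $X\ge0$,
\begin{equation}
\tr(w^{2/3}\cL_ZX)\le-c\tr(w^{5/3}X)+C\tr X .
\label{eq:lyap2}
\end{equation}

Let $v_1,\ldots,v_n$ be a fixed number of linearly independent waves
starting at $0$. Let $F(f)$ be the matrix with entries $(v_a,fv_b)$,
and set
\[
Y_\gamma=\tr\big[F(I)^{-1}F(w^\gamma)\big].
\]
This is the sum of $(u_a,w^\gamma u_a)$ over an orthonormal basis of the
span. Thus $Y_0=n$, and $Y_\gamma$ is increasing and log-convex in
$\gamma$.

\begin{lemma}
\label{lem:graze}
There is $\theta>0$ such that, whenever $g\le\theta N$,
\begin{equation}
\mbox{\rm drift of }Y_{2/3}^3\le C-c\,Y_{2/3}^2Y_{5/3}.
\label{eq:Y3}
\end{equation}
In the closed configuration, for all $y\ge1$,
\begin{equation}
\EE\,Y_{2/3}^3(y)+\EE\int_y^{y+1}\big(Y_1^3+Y_{5/3}\big)dZ\le C .
\label{eq:Ymom}
\end{equation}
In the open configuration (\ref{eq:Ymom}) holds for all $y\ge0$ when
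$n=1$ and $v_1=t$.
\end{lemma}

\begin{proof}
Write $Y=Y_{2/3}$. A constant change of basis does not affect $Y$, so
we may compute the drift at a range where $F(I)=I$. The drift of $F(I)$
has norm at most $C(g/N)^{2/5}Y_1$, by (\ref{eq:up2}) and
(\ref{eq:eta}). It\^o's formula, (\ref{eq:bracket}) and (\ref{eq:lyap})
bound the drift of $Y$ by
\[
-cY_{5/3}+C+C(g/N)^{2/5}YY_1+C\eta^2\big(Y_{4/3}^{1/2}+Y\big)Y_1,
\]
and the density of its bracket by $C\eta^2Y_{4/3}Y_1$. Log-convexity
gives
\[
YY_1+Y_{4/3}^{1/2}Y_1+Y^{5/2}\le CY_{5/3},\qquad
Y_{4/3}Y_1\le YY_{5/3},\qquad Y_1^3\le Y^2Y_{5/3}.
\]
This proves (\ref{eq:Y3}). For $v_1=t$ in the open configuration we
have $Y=\tr(w^{2/3}T)/g\le C(N/g)^{2/5}$. The term with $g/N$ is then at
most $CY_1$, and (\ref{eq:Y3}) holds for all $g$. In this case and in
the closed one, $\partial_Z\EE Y^3\le C-c(\EE Y^3)^{3/2}$, which bounds
$\EE Y^3$ for $Z\ge1$. For $v_1=t$ we also have $Y(0)\le C$. Integrating
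(\ref{eq:Y3}) gives (\ref{eq:Ymom}).
\end{proof}

\subsection{The common profile}
The powers of individual modes fluctuate, so we use a weak seminorm
\[
\tn X=\max_{h\in\mathfrak F}|\tr(hX)|.
\]
The family $\mathfrak F$ consists of the following Hermitian block
diagonal matrices, and of their products with the projections
$1_{w\le K}$, $K>0$:
\begin{itemize}
\item those that represent the real coordinates of $N\mu_j(\cS X)_j$
and $N\mu_j(\cT X)_j$, for $j\le N$, as linear functions of $X$;
\item the identity, and one more prescribed matrix of norm at most one.
\end{itemize}
It has $O(N^2)$ elements, all with $\|w^{-1}h\|\le C$. We have
\begin{equation}
\tn X\le C\|X\|_w,\quad \|\cK_ZX\|_1\le C\tn X,\quad
\xi|\mathfrak s(X,X')|\le C\tn X\,\|X'\|_w .
\label{eq:weak}
\end{equation}

Fix a sequence $y_N\to\infty$. For $y\ge y_N$ and $s\ge1$, choose $Z$
uniformly in $[y,y+s]$, independently of the medium. We call a quantity
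$V$ \emph{negligible} if for every $\delta>0$
\[
\limsup_{s\to\infty}\,\limsup_{N\to\infty}\,\sup_{y\ge y_N}\PP(|V|>\delta)=0,
\]
and \emph{tight} if the left side tends to zero as $\delta\to\infty$. In
the closed configuration the supremum includes the initial data.

\begin{proposition}
\label{prop:profile}
Let $u$, $v$ be waves starting at $y$, such that $(u,w^{2/3}u)$ and
$(v,w^{2/3}v)$ are tight at range $y$. Then $|u(Z)|_w$ and $|v(Z)|_w$
are tight, and
\[
\tn{\,\Pi(vu^\star)(Z)-\big(u(y),v(y)\big)\,p(Z)\,}\quad\mbox{is negligible.}
\]
\end{proposition}

\begin{proof}
By polarization we may take $u=v$. Let $X$ denote $\Pi(vv^\star)$ or
$p$. By (\ref{eq:lyap}),
\begin{equation}
\EE\Big[\frac1s\int_y^{y+s}(v,w^{5/3}v)\,dZ\,\Big|\,\cF_y\Big]\le C\,(v,w^{2/3}v)(y),
\label{eq:v53}
\end{equation}
where $\cF_y$ is the information at range $y$. This gives the tightness
of $|v(Z)|_w$. For fixed $s$, (\ref{eq:lyap}) and the maximal inequality
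show that $\sup_{[y,y+s]}(v,w^{2/3}v)$ is bounded in probability. So is
$\int_y^{y+s}\|X\|_w^2\,dZ$, because
$|v|_w^6\le(v,w^{2/3}v)^2(v,w^{5/3}v)$. For $X=p$ the corresponding
bounds are deterministic.

\emph{Step 1: the fluctuations.} By Duhamel's formula
$X=\widetilde X+\Delta$, where
\[
\tr\big(h\Delta(Z)\big)=\int_y^Z\big[e(h_{Z-Z'})\,dZ'+d\sm(h_{Z-Z'})\big],
\qquad h_x=e^{xQ^\star}he^{xQ},
\]
and
\begin{equation}
\partial_Z\widetilde X=\cL_Z\widetilde X+\cK_Z\Delta+\sigma,\qquad \widetilde X(y)=X(y).
\label{eq:tilde}
\end{equation}
For $h\in\mathfrak F$ the blocks of $h_x$ have norm at most
$Cw_je^{-cw_jx}$. Hence $\|w^{-1}h_x\|\le C$ and $\|h_x\|\le C\varpi(x)$,
where $\varpi(x)=\min(\|w\|,1/x)$ has integral $O(\log N)$ over
$[0,s]$.

We use Nemirovski's inequality: if $n\ge8$ continuous martingales
starting at zero have bracket densities bounded by one process $\alpha$,
then $\EE\max_a\sm_a^2\le C\log n\;\EE\int\alpha$. It follows from
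It\^o's formula for the square of the $\ell^q$ norm, with $q=\log n$.
Stop the integrals that define $\Delta$ when $\int_y^Z\|X\|_w^2$ reaches
$K$. Lemma \ref{lem:transp} and Young's inequality for convolutions
give
\[
\EE\int_y^{y+s}\tn\Delta^2dZ\le C_sK\eta^2\log^2N .
\]
Therefore $\int_y^{y+s}\tn\Delta^2dZ\to0$ in probability for fixed $s$.

\emph{Step 2: the contraction.} Let $\cU(Z,Z')$ be the evolution
generated by $\cL_Z$, for a given path of $R$. It preserves positivity.
For $X'\ge0$,
\begin{equation}
0\le-\tr\cL_ZX'\le C\big[(g/N)^{2/5}+\eta^2\big]\|X'\|_w .
\label{eq:loss}
\end{equation}
The first term bounds $\tr(\overline T\,\cT X')$, and the second comes
from the weight $1/2$ in $\cT$. Thus $\cU$ is a contraction in trace
norm on Hermitian matrices.

In the Dyson series for $\cU$ keep only the term with two factors
$1_\cO\cS$:
\[
\cU(Z+1,Z)X'\ge\int_0^{1/2}\!dx\int_{1/2}^1\!dx'\,
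e^{(1-x')\cQ}1_\cO\cS\,e^{(x'-x)\cQ}1_\cO\cS\,e^{x\cQ}X' .
\]
On $\cO$ we have $w_j\le2$, and $\int_0^{1/2}w_le^{-Cw_lx}dx\ge c$ for
every $l$. Apply the first inequality for $\cS$ in Lemma
\ref{lem:coef}(ii) to the inner factor, and the second to the outer one.
This gives the Doeblin condition
\[
\cU(Z+1,Z)X'\ge cN^{-1}(\tr X')\,1_\cO .
\]
Splitting a Hermitian block diagonal $\Xi$ into its positive and
negative parts, we obtain
\[
\|\cU(Z+1,Z)\Xi\|_1\le(1-c)\|\Xi\|_1+c\,|\tr\Xi| .
\]
Let $\Xi(Z)=\cU(Z,y)\big[\Pi(vv^\star)-|v|^2p\big](y)$. By
(\ref{eq:lyap2}), (\ref{eq:loss}) and (\ref{eq:gmom}),
$\sup_{[y,y+s]}|\tr\Xi|\to0$ in probability for fixed $s$. Since
\[
\|\Xi(Z)\|_1\le C|v(y)|^2e^{-c(Z-y)}+\sup_{[y,y+s]}|\tr\Xi|,
\]
the quantity $\|\Xi(Z)\|_1$ is negligible.

\emph{Step 3.} By (\ref{eq:tilde}), (\ref{eq:weak}) and the first two
steps, $\Pi(vv^\star)(Z)-|v(y)|^2p(Z)$ is the sum of a term that is
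negligible in $\tn\cdot$ and a term that is negligible in trace norm.
Its product with $1_{w\le K}$ is therefore negligible in $\tn\cdot$ for
each $K$. The rest has seminorm at most $CK^{-2/3}$ times a tight
quantity, by (\ref{eq:v53}).
\end{proof}

For column vectors let $\zeta(u,v)=u^T\overline Bv$. The weight $1/2$ in
$\cT$ was chosen so that
\[
\av{\zeta(u',v')\overline{\zeta(u,v)}}=
\mathfrak s\big(\Pi(u'u^\star),\Pi(v'v^\star)\big)+
\mathfrak s\big(\Pi(v'u^\star),\Pi(u'v^\star)\big).
\]
By (\ref{eq:weak}), for four vector waves as in Proposition
\ref{prop:profile},
\begin{equation}
\xi\av{\zeta(u',v')\overline{\zeta(u,v)}}(Z)-
\vartheta(Z)\big[(u,u')(v,v')+(u,v')(v,u')\big](y)
\label{eq:iso}
\end{equation}
is negligible. The expression in square brackets is the covariance
postulated by the isotropy hypothesis. It fails for general vectors,
but it holds asymptotically for transmitted waves.

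\subsection{Closed equations for the moments}
Consider the open configuration and let $g_q=\tr T^q$. Denote by
$\mathfrak b_q$ the drift of $g_q$ and by $\mathfrak a_{qq'}$ the
density of $[g_q,g_{q'}]$. Write ${\sf S}_q$ for the signed sum
$q\big(\sum_{a+b=q}-\sum_{a+b=q+1}\big)$ over $a,b\ge1$, and define
\begin{equation}
\mathcal B_q={\sf S}_q\,(g_ag_b+g_{a+b}),\qquad
\mathcal A_{qq'}=4qq'(g_{q+q'}-g_{q+q'+1}).
\label{eq:AB}
\end{equation}

\begin{proposition}
\label{prop:closure}
If $Z_N\to\infty$, then
\[
\frac1{Z_N}\,\EE\int_0^{Z_N}\left[
\frac{|\xi\mathfrak b_q-\vartheta\mathcal B_q|}{(1+g)^2}+
\frac{|\xi\mathfrak a_{qq'}-\vartheta\mathcal A_{qq'}|}{(1+g)^3}\right]dZ\to0 .
\]
\end{proposition}

\begin{proof}
Apply It\^o's formula to $g_q=\tr(I-r^\star r)^q$, using (\ref{eq:r}).
Only the mixed second derivatives in $r$ and $\overline r$ contribute,
because $B$ is circular. With
$\mathfrak q(X,X')=\av{\tr(X'^{\,T}\overline BXB)}$ we get
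\begin{equation}
dg_q={\sf S}_q\,\mathfrak q\big(tG^{a-1}t^\star,tG^{b-1}t^\star\big)\,dZ
+2q\operatorname{Re}\tr\big(tG^{q-1}\overline r\,t^Td\overline B\big).
\label{eq:gq}
\end{equation}
Let $Y_\gamma=\tr(w^\gamma T)/g$. By Lemma \ref{lem:coef}(i),
\begin{equation}
\xi|\mathfrak b_q|+\xi|\mathfrak a_{qq'}|\le Cg^2Y_1^2 .
\label{eq:dom}
\end{equation}
By (\ref{eq:Ymom}) the integrand in the proposition is uniformly
integrable. It suffices to show that it is negligible, with
$y_N=\sqrt{Z_N}$.

\emph{Step 1: freezing $r$.} Fix $s$. By (\ref{eq:r}), the total bracket
of $r$ on $[y,y+s]$ is at most $CN^{-1}\int g^2Y_1^2$. Since $g$ is a
supermartingale, $|r(Z)-r(y)|$ is of order $g(y)/\sqrt N$ in
probability. Also $(g_q(Z)-g_q(y))/g(y)\to0$ in probability, by
(\ref{eq:dom}) and $g(y)/N\to0$.

Replace $G$ and $r$ in (\ref{eq:gq}) by their values at $y$, leaving
$t=t(Z)$. By (\ref{eq:up1}) this changes $\xi\mathfrak a_{qq'}$ by at
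most $Cg^2Y_1^2|r(Z)-r(y)|$, which is negligible after division by
$(1+g)^3$. For the drift, let $\Delta'$ be the matrix absolute value of
$G(Z)^{a-1}-G(y)^{a-1}$. By (\ref{eq:up2}) the change in
$\xi\mathfrak b_q$ is bounded by terms $CgY_1\tr(wt\Delta't^\star)$, and
for every $K$
\[
\tr(wt\Delta't^\star)\le CK\sqrt g\,|r(Z)-r(y)|+K^{-2/3}g\,Y_{5/3}.
\]
Since $g/N\to0$, this change is negligible after division by $g^2$.

\emph{Step 2: the frozen coefficients.} Write $T_n=T_n(y)$. By the
Takagi factorization there is an orthonormal basis $(e_n)$ with
$r(y)=\sum\sqrt{1-T_n}\,\overline{e_n}e_n^\star$. The waves
$v_n=te_n/\sqrt{T_n}$ are orthonormal at range $y$. The frozen
coefficients are
\begin{gather*}
{\sf S}_q\sum_{n,m}T_n^aT_m^b\av{|\zeta(v_n,v_m)|^2},\\
2qq'\sum_{n,m}T_n^qT_m^{q'}\sqrt{(1-T_n)(1-T_m)}\,
\operatorname{Re}\av{\zeta(v_n,v_n)\overline{\zeta(v_m,v_m)}} .
\end{gather*}
If the two averages are replaced by $\vartheta(1+\delta_{nm})/\xi$ and
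$2\vartheta\delta_{nm}/\xi$, these become
$\vartheta\mathcal B_q(y)/\xi$ and $\vartheta\mathcal A_{qq'}(y)/\xi$.

To justify the replacement, choose $n$ and $m$ at random at range $y$,
independently, with probabilities $T_n/g(y)$. Then
$\EE(v_n,w^{2/3}v_n)(y)=\EE Y_{2/3}(y)\le C$, so (\ref{eq:iso}) applies.
The error in the replacement, multiplied by $\xi$, is thus negligible
for the random pair $(n,m)$. It is bounded by
$C(1+|v_n|_w^2)(1+|v_m|_w^2)$, and we need that its average over $(n,m)$
is negligible.

By Proposition \ref{prop:profile}, $|v_n(Z)|^2-1$ is negligible. Since
$\EE|v_n(Z)|^2\le1$, it tends to zero in $L^1$ in the same iterated
limit. Moreover $|v_n|_w^2\le K|v_n|^2+K^{-2/3}(v_n,w^{5/3}v_n)$, so by
(\ref{eq:v53}) the variables $|v_n|_w^2$ are asymptotically uniformly
integrable. The pairs with $\max(|v_n|_w,|v_m|_w)>K'$ therefore
contribute at most the product of an average over one index, which is
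small in $L^1$ for large $K'$, and a tight average over the other.
Bounded convergence applies to the remaining pairs.
\end{proof}

\section{Cumulative scattering effects}
\label{sect:main}
We now state and prove the main results. They concern the solutions of
(\ref{eq:max}), under the assumptions of section \ref{sect:setup}. In
the first three theorems the limit $\epsilon\to0$ is given by
Proposition \ref{prop:diff}, so their proofs deal with the diffusion
(\ref{eq:P}).

\subsection{The transmitted wave}

\begin{theorem}
\label{thm:profile}
Let $Z_N\to\infty$. For each $N$ let ${\bf a}\ne0$ be a vector of
incident amplitudes, and $f$ a Hermitian block diagonal matrix with
$\|f\|\le1$. With $v=t^\epsilon(Z/\epsilon^2){\bf a}$ and
$R=R^\epsilon(Z/\epsilon^2)$,
\[
\lim_{N\to\infty}\lim_{\epsilon\to0}\frac1{Z_N}\int_0^{Z_N}
\EE\left|\frac{(v,fv)}{|v|^2}-\frac3{4M}\tr\big[f(\mu+R\mu R^\star)\big]\right|dZ=0 .
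\]
\end{theorem}

\noindent\textbf{Discussion.} This is what takes the place of the
equipartition regime of \cite{AB} when backscattering is kept. There is
no upper restriction on $Z_N$, so the result holds also when the waves
are localized and $|v|$ is exponentially small. The formula is the wave
analogue of the relation between the escape and reflection functions of
a thick atmosphere \cite{Ch,vdH}.

\begin{proof}
Take $y_N=\sqrt{Z_N}$. By (\ref{eq:gmom}), the probability that $g$
exceeds $\theta N$ after range $y_N/2$ tends to zero. Kill the process
when this happens, and apply (\ref{eq:Y3}) with $v_1=t{\bf a}$. The
differential inequality in the proof of Lemma \ref{lem:graze} shows that
$Y_{2/3}(y)$ is tight for $y\ge y_N$. Now apply Proposition
\ref{prop:profile} to $v/|v(y)|$, with $f\in\mathfrak F$. The integrand
is negligible and bounded.
\end{proof}

\subsection{Ohm's law and the open channels}

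\begin{theorem}
\label{thm:ohm}
Let $Z_N\to\infty$ and $Z_N/\xi\to0$, and write
$T_n=T_n^\epsilon(Z_N/\epsilon^2)$. For every $F\in C[0,1]$ and $q\ge1$,
\[
\lim_{N\to\infty}\lim_{\epsilon\to0}\EE\left|\frac{Z_N}\xi\sum_nT_nF(T_n)
-\int_0^1\frac{F(T)\,dT}{2\sqrt{1-T}}\right|^q=0 .
\]
\end{theorem}

\noindent\textbf{Discussion.} The case $F=1$ is Ohm's law. The fraction
of power transmitted, averaged over the incident modes, is
$4\ell/(3Z_N)$ to leading order, and tends to zero. Nevertheless, for
each $\delta>0$ the number of eigenvalues above $1-\delta$ is of order
$\xi/Z_N$. The corresponding incident waves cross the opaque waveguide
almost without reflection.

\begin{proof}
Let $h=Z_N/\xi$ and $\pi_q(\tau)=h\,g_q(\tau Z_N)$. We also allow $h=1$,
for use in the next theorem. On compact subsets of $\{\tau>0\}$ the
supremum of $\pi_1$ is bounded in probability, by (\ref{eq:gmom}). By
(\ref{eq:dom}) the drift and the bracket density of $\pi_q$ are at most
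$C\pi_1^2Y_1^2$, and $\EE\int Y_1^3d\tau\le C$. Hence the laws of
$(\pi_q)_{q\ge1}$ are relatively compact in
$C(0,\infty)^{\mathbb N}$.

By Proposition \ref{prop:closure} we may replace $\xi\mathfrak b_q$ and
$\xi\mathfrak a_{qq'}$ by $\vartheta\mathcal B_q$ and
$\vartheta\mathcal A_{qq'}$. By Lemma \ref{lem:clock} and the
equicontinuity of the paths, we may then replace $\vartheta$ by $1$. If
$h=1$, every limit point has drifts $\mathcal B_q$ and bracket densities
$\mathcal A_{qq'}$. If $h\to0$, the brackets and the linear terms
disappear, and every limit point solves
\begin{equation}
\pi_q'={\sf S}_q\,\pi_a\pi_b,\qquad 0\le\pi_q\le\pi_1 .
\label{eq:ode}
\end{equation}

Let $h\to0$. The drift of $1/(1+g)$ is at most $CY_1^2/N$, so
$\EE[1/(1+g(Z))]\le C(1+Z)/N$. In the limit
$\EE[1/\pi_1(\tau)]\le C\tau$. Since $\pi_1'=-\pi_1^2$, we get
$\pi_1=1/\tau$. If two solutions of (\ref{eq:ode}) agree up to the index
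$q-1\ge1$, their $q$-th components differ by a multiple of
$\tau^{-2q}$. The difference is at most $1/\tau$, so it vanishes.

It remains to check that $\pi_q=c_q/\tau$ is a solution, where
$c_q=\int_0^1T^{q-1}dT/(2\sqrt{1-T})$. With $x=\sin^2\phi$ we have
$\sum c_qx^q=\phi\tan\phi$. Equation (\ref{eq:ode}) becomes
\[
\sum_qc_qx^q/q=(1/x-1)(\phi\tan\phi)^2=\phi^2,
\]
which holds because $x\,\partial_x\phi^2=\phi\tan\phi$. The theorem
follows by polynomial approximation of $F$ and (\ref{eq:gmom}).
\end{proof}

\subsection{The transition to localization}
Let $W_1,W_2,\ldots$ be independent standard Brownian motions, and
\[
J_d(x)=\prod_{n\le d}\sinh2x_n\prod_{n<m\le d}\sinh(x_m-x_n)\sinh(x_m+x_n).
\]
The DMPK equation with $d$ channels and time reversal symmetry is
\begin{equation}
dx_n=dW_n+\tfrac12\,\partial_n\log J_d(x)\,d\tau,\qquad n=1,\ldots,d.
\label{eq:dmpk}
\end{equation}
Butz \cite{Bu} proved, in the variables ${\rm sech}^2x_n$, that it has a
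unique strong solution starting at $0$ or in the chamber
$\{0<x_1<\ldots<x_d\}$, and that this solution lies in the chamber for
$\tau>0$. Let $x^{(d)}$ be the solution starting at $0$. Set
$T_n^{(d)}={\rm sech}^2x_n^{(d)}$ for $n\le d$, and $T_n^{(d)}=0$ for
$n>d$.

\begin{theorem}
\label{thm:dmpk}
As $d\to\infty$, the process $(T_n^{(d)})_{n\ge1}$ converges in
probability in $C((0,\infty);\ell^1)$ to a limit $(T_n^{(\infty)})$. As
$\epsilon\to0$ and then $N\to\infty$,
\[
\big(T_n^\epsilon(\tau\xi/\epsilon^2)\big)_{n\ge1}\longrightarrow
\big(T_n^{(\infty)}(\tau)\big)_{n\ge1}
\]
in law in the same space, and all moments of the conductance converge.
As $\tau\to0$, the variable $\sum_nT_n^{(\infty)}(\tau)-1/\tau$
converges in law, and with all its moments, to a Gaussian with mean
$-1/3$ and variance $2/15$.
\end{theorem}

\vspace{0.05in}
\noindent\textbf{Discussion.} The frequency, the cross-section and the
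statistics of the medium enter only through $\xi$. Thus for Maxwell's
equations the deviation from the DMPK theory does vanish for many
modes, which is the question raised in \cite{BBD} for the Anderson
model. The numbers $-1/3$ and $2/15$ are the weak localization
correction and the universal conductance variance predicted in
\cite{MS}.

\begin{proof}
Take $h=1$ in the previous proof, and let $(g_q(\tau))$ be a limit
point. The set of nonincreasing sequences $(T_n)$ in $[0,1]$ and numbers
$g$ with $\sum T_n\le g\le K$ is compact in the product topology. The
map to $g_1=g$, $g_q=\sum T_n^q$ for $q\ge2$, is continuous and
injective on it. Hence the limit point determines continuous processes
$T_n(\tau)$ with $\sum T_n\le g$.

It has drifts and brackets (\ref{eq:AB}), and by (\ref{eq:gmom})
\begin{equation}
\EE\,g(\tau)\le C/\tau,\qquad \EE\,g(\tau)^q\le C_q(1+1/\tau)^q .
\label{eq:limmom}
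\end{equation}
Moreover,
\begin{equation}
\tau g_q(\tau)\to c_q\quad\mbox{in probability as }\tau\to0 .
\label{eq:entr}
\end{equation}
Otherwise a diagonal choice of $\tau_N\to0$ with $\tau_N\xi\to\infty$
would contradict Theorem \ref{thm:ohm}. We show in appendix
\ref{ap:dmpk} that these properties imply $g=\sum T_n$ and
$T_n=\lim_dT_n^{(d)}$ in the stated sense, for suitable Brownian
motions $W_n$, and that they imply the Gaussian limit. Thus the limit
point is unique. Convergence of each $T_n$ and of their sum gives
convergence in $\ell^1$. The moments converge by (\ref{eq:gmom}).
\end{proof}

\subsection{The localization length}
In the last result the length of the waveguide tends to infinity first,
at fixed $\epsilon$.

\begin{theorem}
\label{thm:loc}
For small $\epsilon$ and $n\le M$, the limit
\[
\gamma_n^\epsilon=-\lim_{z\to\infty}\frac1{2z}\log T_n^\epsilon(z)
\]
exists almost surely and is deterministic. For each fixed $n$,
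\[
\lim_{N\to\infty}\limsup_{\epsilon\to0}\left|\frac{\xi\gamma_n^\epsilon}{\epsilon^2}-n\right|=0 .
\]
\end{theorem}

\noindent\textbf{Discussion.} No incident wave is transmitted better
than $T_1^\epsilon$. The localization length is therefore
\[
\frac1{\gamma_1^\epsilon}\sim\frac{4M\ell}{3\epsilon^2}\sim\frac{2k^2|\Omega|\,\ell}{3\pi\epsilon^2}.
\]
This is the length at which Ohm's law predicts unit conductance, so the
criterion of Thouless \cite{Th} holds with constant exactly one.

\begin{proof}
Translating the random section changes the law of its propagator only
through conjugation by a diagonal unitary element of $\GG$. By
(\ref{eq:mult}), $\log\|\wedge^mP^\epsilon(z_1,z_0)\|+C$ is a stationary
subadditive process for each $m$. Kingman's theorem gives the existence
of the $\gamma_n^\epsilon$. They are deterministic because the range of
dependence is finite.

\emph{Step 1: a cocycle.} Let $\mathfrak X$ be the compact set of pairs
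$x=(R(0),V)$, where $R(0)$ is symmetric and unitary, and $V$ is an
$M\times n$ matrix with $V^\star V=I$ and $R(0)\overline V=V$. For
$P\in\GG$ define $t$, $R$ by (\ref{eq:action}) and let $V'=tV$. Then
$R\overline{V'}=V'$, so $V'^\star V'$ is real. Set
\[
Px=\big(R,V'(V'^\star V')^{-1/2}\big)\in\mathfrak X,\qquad
\Phi(P,x)=\log\det V'^\star V' .
\]
The function $\Phi$ is continuous, $|\Phi(P,x)|\le2n\log\|P\|$, and
\[
\Phi(P'P,x)=\Phi(P',Px)+\Phi(P,x).
\]

Let $x_0=(e^{i\alpha}I,e^{i\alpha/2}O)$, where the angle $\alpha$ and
the real orthonormal frame $O$ are uniformly distributed and
independent of the medium. We claim that $\Phi(P,x_0)-\log(T_1\cdots T_n)$
is bounded in probability, uniformly in $P\in\GG$. In terms of the
matrices of the open configuration,
$V'=e^{i\alpha/2}t(I-e^{i\alpha}r)^{-1}O$. The matrix $I-e^{i\alpha}r$
has norm at most $2$, and $\log|\det(I-e^{i\alpha}r)|$ has zero mean in
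$\alpha$. So its inverse is bounded in probability. Next,
$V'^\star V'=O^TSO$ with a real positive matrix $S$. The ratio of
$\det O^TSO$ to the product of the $n$ largest eigenvalues of $S$ lies
between $(\det O^TO')^2$ and $1$, where $O'$ is the corresponding frame
of eigenvectors. The law of $\det O^TO'$ does not depend on $O'$, and the
claim follows. Since $\log\|P^\epsilon(z)\|\le C(1+z)$, we conclude that
\begin{equation}
\lim_{z\to\infty}z^{-1}\EE\,\Phi(P^\epsilon(z),x_0)=-2(\gamma_1^\epsilon+\ldots+\gamma_n^\epsilon).
\label{eq:sumgamma}
\end{equation}

\emph{Step 2: the diffusion.} Let $v_1,\ldots,v_n$ be the columns of
$t(Z)V$ in the closed configuration. Since $v_a^\star R=v_a^T$,
\[
d(v_a,v_b)=-2\operatorname{Re}\big(v_a^Td\overline B\,v_b\big).
\]
Hence $\Phi(P(Z),x)$ has drift $-\sum_{a,b}\av{|\zeta(u_a,u_b)|^2}$, where
$(u_a)$ is an orthonormal basis of the real span of the $v_a(Z)$. After
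multiplication by $\xi$ this is bounded by $CY_1^2$.

Orthonormalize the waves at range $y\ge y_N=N$. Lemma \ref{lem:graze}
allows us to apply Proposition \ref{prop:profile}. At range $Z$ the Gram
matrix differs from $I$ by a negligible amount. By (\ref{eq:iso}),
$\xi$ times the drift differs from $-n(n+1)\vartheta$ by a negligible
amount. We have uniform integrability for $Z\ge1$ by (\ref{eq:Ymom}),
and $Y_1^2\le CN^{6/5}$ for $Z\le1$. With $Z_N=N^2$, Lemma
\ref{lem:clock} gives
\begin{equation}
\delta_N:=\sup_{x\in\mathfrak X}\Big|\frac\xi{Z_N}\EE\,\Phi(P(Z_N),x)+n(n+1)\Big|\to0 .
\label{eq:deltaN}
\end{equation}

\emph{Step 3: fixed $\epsilon$.} Fix $N$ and let $z_m=mZ_N/\epsilon^2$.
By Lemma \ref{lem:closed},
\[
P^\epsilon(z_{m+1})=P^\epsilon(z_{m+1},z_m+\rho)\,[I+O(\epsilon)]\,P^\epsilon(z_m).
\]
The first factor is independent of $P^\epsilon(z_m)x_0$. Up to
conjugation by a unitary element of $\GG$, on which $\Phi$ vanishes, it
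has the law of $P^\epsilon(Z_N/\epsilon^2-\rho)$. The function $\Phi$ is
uniformly continuous on compact sets, and Proposition \ref{prop:diff}
gives weak convergence and uniform integrability. Therefore the
expected increment of $\Phi(P^\epsilon(z),x_0)$ from $z_m$ to $z_{m+1}$,
multiplied by $\xi/Z_N$, is within $\delta_N+o(1)$ of $-n(n+1)$ as
$\epsilon\to0$, uniformly in $m$. By (\ref{eq:sumgamma}),
\[
\limsup_{\epsilon\to0}\big|2\xi\epsilon^{-2}(\gamma_1^\epsilon+\ldots+\gamma_n^\epsilon)-n(n+1)\big|\le\delta_N .
\]
The theorem follows from (\ref{eq:deltaN}) by taking differences in $n$.
\end{proof}

\section{Summary}
\label{sect:summary}
We analyzed Maxwell's equations in a rectangular waveguide with a
weakly random filling and many modes, at ranges much longer than the
transport mean free path. The modes are not statistically equivalent,
but scattering gives all transmitted waves the same profile. As a
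result, the transmission eigenvalues depend on the waveguide only
through $\xi=\frac43M\ell$. They follow Ohm's law and the bimodal law
below this scale and the infinite DMPK process on it. Beyond it they
decay exponentially, with equally spaced exponents. Extending the
results to a strength $\epsilon$ that does not depend on the
cross-section remains open.

\appendix
\section{The evanescent waves and the diffusion limit}
\label{ap:diff}
In this appendix $\Omega$ is fixed and the constants may depend on it.

\subsection{Proof of Lemma \ref{lem:closed}}
In the basis $\phi_{j,a}\ve_ae^{i\beta z}$, the operator
$\vec\nabla\times\vec\nabla\times\,-\,k^2$ is multiplication by
$K^TK-KK^T-k^2$, where $K=(\pi j_1/L_1,\pi j_2/L_2,\beta)^T$. The inverse
of this matrix is
\[
\frac{I-KK^T/k^2}{\beta^2+\lambda_j-k^2}.
\]
For $\lambda_j>k^2$ it is analytic and bounded in a strip
$|\operatorname{Im}\beta|\le4\delta$, uniformly in $j$. For $j\le N$ it
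is the sum of the constant $-\ve_3\ve_3^{\,T}/k^2$ and two simple poles
at $\pm\beta_j$. The residues are $\pm1/(2\beta_j)$ times the
projections on the forward and backward polarizations.

Let $\Gamma$ be the Fourier multiplier obtained by removing the poles.
It is bounded, self-adjoint and real. Its blocks between unit range
intervals at distance $d$ have norm at most $Ce^{-4\delta d}$. We write
$\nu$ for $\nu1_{(z_0,z_1)}$. The solutions of (\ref{eq:max}) are then
given by
\[
\vE=\cE\psi+\epsilon k^2\Gamma(\nu\vE),\qquad
\partial_z\psi=\tfrac{i\epsilon k}2\,\Sigma\cE^\star\nu\vE .
\]
For small $\epsilon$ we eliminate $\vE$ and obtain the closed system
\begin{equation}
\partial_z\psi=\epsilon\mathcal M_\nu\psi,\qquad
\mathcal M_\nu=\tfrac{ik}2\,\Sigma\cE^\star V_\nu\cE,\qquad
V_\nu=\sum_{m\ge0}(\epsilon k^2\nu\Gamma)^m\nu .
\label{eq:closedsys}
\end{equation}
The blocks of $V_\nu$ at distance $d$ have norm at most
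$Ce^{-2\delta d}$. Therefore $\psi\mapsto\epsilon\int_y^z\mathcal M_\nu\psi$
has norm $O(\epsilon)$ for the norm $\sup_ze^{-\delta|z-y|}|\psi(z)|$.
For every $y$, system (\ref{eq:closedsys}) has a unique solution with
given $\psi(y)$, and $|\psi(z)|\le2e^{\delta|z-y|}|\psi(y)|$. The
solution is constant on each side of the random section, which defines
the propagator. The flux $\psi^\star\Sigma\psi$ has the same value on
both sides, because $V_\nu$ is self-adjoint. Together with the symmetry
$({\bf a},{\bf b})\mapsto(\overline{\bf b},\overline{\bf a})$, this shows
that the propagator is in $\GG$.

To prove (\ref{eq:mult}), split $\nu=\nu_-+\nu_+$ at range $y$. Let
$\psi$ solve (\ref{eq:closedsys}) with $|\psi(y)|=1$. For $z>y$,
\[
\partial_z\psi=\epsilon\mathcal M_{\nu_+}\psi+F,\qquad
F=\epsilon(\mathcal M_\nu-\mathcal M_{\nu_+})\psi .
\]
Every term in the series for $F$ contains $\Gamma$ and $\nu_-$, so the
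$L^2$ norm of $F$ on $[y+d,y+d+1]$ is at most
$C\epsilon^2e^{-2\delta d}$. The equation
\[
\widetilde\psi(z)=-\int_z^\infty\big(\epsilon\mathcal M_{\nu_+}\widetilde\psi+F\big)
\]
is a contraction for the norm
$\sup_{z\ge y}e^{\delta(z-y)}|\widetilde\psi(z)|$, and its solution has
norm $O(\epsilon^2)$. The difference $\psi-\widetilde\psi$ solves the
system for $\nu_+$. Hence
$\psi_+=P^\epsilon(z_1,y)[I+O(\epsilon^2)]\psi(y)$. The same argument on
the left gives (\ref{eq:mult}).

Finally, for a section $(y,y+l)$ with $l\le\epsilon^{-1/4}$, iteration
of (\ref{eq:closedsys}) gives
\begin{equation}
P^\epsilon(y+l,y)=I+\epsilon X+\epsilon^2Y+O\big(\epsilon^3(1+l)^3\big).
\label{eq:born}
\end{equation}
With $\mathcal M(z)=\frac{ik}2\Sigma\cE^\star\nu\cE$, the coefficients are
\[
X=\int\mathcal M\,dz,\qquad
Y=\iint_{z'<z}\mathcal M(z)\mathcal M(z')\,dz'dz+
\frac{ik^3}2\int\Sigma\cE^\star\nu\,\Gamma(\nu\cE)\,dz .
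\]
They satisfy $X=O(1+l)$ and $Y=O((1+l)^2)$. $\Box$

\subsection{Proof of Proposition \ref{prop:diff}}
Let $l=\epsilon^{-1/4}$. We have $\EE X=0$ and $\EE|X|^4\le Cl^2$. By
stationarity, the finite range of dependence and the decay of $\Gamma$,
each entry of $\EE[X\otimes X]$ and of $\EE Y$ equals a constant times
$\int_y^{y+l}e^{i\omega z}dz$, up to $O(1)$. Here $\omega$ is an integer
combination of the $\beta_j$, and only $\omega=0$ survives division by
$l$. Thus, uniformly in $y$, $l^{-1}\EE[X\otimes X]$ converges to the
covariance of the noise in (\ref{eq:P}), and $l^{-1}\EE Y$ converges to
a matrix ${\rm diag}(D,\overline D)$ with $D$ block diagonal. Let
$\mathcal G$ be the generator of the linear equation (\ref{eq:P}) with
this $D$.

Let $\varphi$ be a smooth compactly supported function on the
invertible matrices, or $\varphi(P)=\log|P|$. The first three
derivatives of $X\mapsto\varphi((I+X)P)$ are bounded near $X=0$,
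uniformly in $P$. Denote the first two at $X=0$ by $\varphi'$,
$\varphi''$. By (\ref{eq:mult}) and (\ref{eq:born}),
\[
\Delta_y:=\varphi(P^\epsilon(y+l))-\varphi(P^\epsilon(y))=
\varphi'[\epsilon X+\epsilon^2Y]+\tfrac12\epsilon^2\varphi''[X,X]+o(\epsilon^2l),
\]
with derivatives evaluated at $P^\epsilon(y)$.

Let $\mathcal H_y$ be generated by the medium to the left of $y$. Then
$\EE[X|\mathcal H_y]=O(1)$ and
$P^\epsilon(y)=[I+O(\epsilon)]P^\epsilon(y-\rho)$. After conditioning on
$\mathcal H_y$ we may therefore evaluate the derivatives at
$P^\epsilon(y-\rho)$, with an error $O(\epsilon^2+\epsilon^3l^2)$. Since
$X$ and $Y$ are independent of $\mathcal H_{y-\rho}$,
\begin{equation}
\EE[\Delta_y|\mathcal H_{y-\rho}]=\epsilon^2l\,\big[\mathcal G\varphi(P^\epsilon(y-\rho))+o(1)\big],
\qquad \EE\Delta_y^4\le C\epsilon^4l^2 .
\label{eq:mp}
\end{equation}

Sum separately over the even and the odd multiples $y$ of $l$, and use
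Burkholder's inequality. The increment of
$\varphi(P^\epsilon(Z/\epsilon^2))$ between grid points $Z$, $Z'$ in a
bounded interval has fourth moment at most $C|Z-Z'|^2$. This gives the
moment bound and tightness. By (\ref{eq:mp}), every limit point solves
the martingale problem for $\mathcal G$, which is well posed. The limit
takes values in $\GG$, so It\^o's formula for $P^\star\Sigma P$ gives
$D+D^\star=\av{B\overline B}-\av{A^2}$. $\Box$

\section{The coupling coefficients}
\label{ap:coef}
We prove Lemma \ref{lem:coef}. Let
$C_m=\cos(\pi m_1x_1/L_1)\cos(\pi m_2x_2/L_2)$. The covariance $\cR$ is
even in each variable and supported in $|\vx|\le\rho$. Hence $C_m$ is an
eigenfunction of the covariance operator of $\cN_\omega(\cdot,1)$, except
within distance $\rho$ of the walls. In the orthonormal cosine basis
the entries of this operator are, uniformly,
\begin{equation}
\delta_{mm'}\,\widehat\cR(\pi m_1/L_1,\pi m_2/L_2,\omega)+O(1/L_1).
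\label{eq:cos}
\end{equation}
If $j_1j_2l_1l_2\ne0$, then
\begin{equation}
E_j^\star E_l=\frac1{|\Omega|}\sum_\sigma\sigma_1\sigma_2\,U_j^T\sigma U_l\;
C_{(j_1-\sigma_1l_1,\,j_2-\sigma_2l_2)},
\label{eq:prod}
\end{equation}
where $\sigma={\rm diag}(\sigma_1,\sigma_2,1)$ and $\sigma_1,\sigma_2=\pm1$.
The same formula holds for $E_j^\star\overline{E_l}$ with
$\sigma={\rm diag}(\sigma_1,\sigma_2,-1)$. In both cases the argument of
$\widehat\cR$ in (\ref{eq:cos}) is $k(\vn_j-\sigma\vn_l)$, which has norm
at most $2k$. The four cosines are orthogonal, and so are the three
diagonal entries of $\sigma$ as functions of $(\sigma_1,\sigma_2)$.
Therefore, for any block $Y$,
\begin{equation}
\av{|\tr Y^TA_{jl}|^2}\asymp\av{|\tr Y^TB_{jl}|^2}\asymp
\frac{w_jw_l}N\sum_{a=1}^3\big|(U_jYU_l^T)_{aa}\big|^2,
\label{eq:two}
\end{equation}
where $\asymp$ means equality up to bounded factors. If one of the four
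indexes vanishes, at most one component $a$ contributes, and
(\ref{eq:two}) holds again by (\ref{eq:cos}).

\emph{Item (i).} The first bound follows from (\ref{eq:two}). For
vectors $u$, $v$ it gives
$\av{|u^\star Av|^2+|u^\star Bv|^2}\le C|u|_w^2|v|_w^2/N$. Here we use
independence, and the triangle inequality for the correlated blocks
$A_{jj}$. The singular value decomposition of $w^{1/2}Yw^{1/2}$ gives
(\ref{eq:up1}), and the spectral decomposition of $f$ gives
(\ref{eq:up2}).

\emph{Item (ii).} By (\ref{eq:two}), for unit vectors $u$, $v$,
\[
\av{|u^\star A_{jl}v|^2}\ge\frac{cw_jw_l}N\sum_a|(U_ju)_a|^2|(U_lv)_a|^2 .
\]
For $j\in\cO$, the sum of $|(U_ju)_a|^2$ over an orthonormal basis is
$1-(\vn_j)_a^2\ge1/2$. This proves the inequality for the trace, and
summing it over $\cO$ gives $\Lambda\ge cw$. The bound $\Lambda\le Cw$
follows from (i). For $j\in\cO$, a unit vector orthogonal to $\vn_j$ has
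at least two components of modulus at least $1/5$. Two such vectors have
one of these components in common. The sum over $a$ is therefore bounded
below when $j,l\in\cO$, which proves the last inequality.

\emph{Item (iii).} For a vector $u$ let $u^a\in\mathbb C^N$ have the
entries $\sqrt{w_j}(U_ju_j)_a$. By independence and (\ref{eq:two}),
\[
\av{|\zeta(u,u')|^2}\ge\frac cN\sum_a\big|u^a(u'^a)^T+u'^a(u^a)^T\big|^2
\ge\frac{c}N\sum_a|u^a|^2|u'^a|^2 .
\]
Sum over the columns $u$, $u'$ of $v$, and use $\sum_a|u^a|^2=|u|_w^2$.

\emph{Item (iv).} Fix $l$. By (\ref{eq:cutoff}), any set of $o(N)$
indexes $j$ satisfies $\sum w_j=o(N)$. We may therefore discard the
$O(\sqrt N)$ indexes with $j_1\in\{0,l_1\}$ or $j_2\in\{0,l_2\}$. For
the others, (\ref{eq:cos}) and (\ref{eq:prod}) give
\[
\av{A_{lj}A_{lj}^\star}=\frac{k^2w_lw_j}{16|\Omega|}\Big[\sum_{\vn=\sigma\vn_j}
\widehat\cR\big(k(\vn_l-\vn)\big)\,U_l^T(I-\vn\vn^T)U_l+o(1)\Big].
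\]
The same formula holds for $\av{B_{lj}B_{lj}^\star}$, with the other
four matrices $\sigma$. It remains valid when $l_1l_2=0$. In that case
the cosines in (\ref{eq:prod}) coincide in pairs, and the normalization
of $E_l$ changes by $1/\sqrt2$.

The measures $\pi^2(k^2|\Omega|)^{-1}\sum_jw_j\delta_{\vn_j}$ converge to
the area measure on an octant of $S^2$, because (\ref{eq:cutoff})
controls the terms with small $\mu_j$. Hence, uniformly in $l$, the
$l$-th block of $w^{-1}(\Lambda\chi-\cS\chi+\overline{\cT\chi})$ is
\[
\frac{\ell k^4}{16\pi^2}\int_{S^2}\widehat\cR\big(k(\vn_l-\vn)\big)\,
U_l^T(I-\vn\vn^T)U_l\;\ve_3\cdot(\vn_l-\vn)\,d\vn+o(1).
\]
Average over rotations about $\vn_l$. The terms that are odd in the
component of $\vn$ orthogonal to $\vn_l$ vanish. The last factor becomes
$\mu_l(1-\vn\cdot\vn_l)$, and the matrix becomes
$\frac12[1+(\vn\cdot\vn_l)^2]I$. By (\ref{eq:ell}) the result is
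$\mu_lI+o(1)$. $\Box$

\section{The infinite DMPK process}
\label{ap:dmpk}
Let $(g_q)$, $(T_n)$ be a limit point as in the proof of Theorem
\ref{thm:dmpk}. By (\ref{eq:limmom}) the martingale parts of the $g_q$
are true martingales. Define the measure
$\varrho=\sum T_n\delta_{T_n}+(g-\sum T_n)\delta_0$. For smooth $f$ with
$f(0)=0$ let $\{f\}=\int f(T)T^{-1}\varrho(dT)$ and $F=(1-T)f'$. The drift
of $\{f\}$ is
\begin{equation}
\iint\frac{F(T)-F(T')}{T-T'}\,\varrho(dT)\varrho(dT')+\int TF'(T)\,\varrho(dT),
\label{eq:lin}
\end{equation}
and the bracket of $\{f\}$ and $\{\widetilde f\}$ has density
$4\int T(1-T)f'\widetilde f'\,d\varrho$. For $f=T^q$ these formulas are
(\ref{eq:AB}), and they extend by approximation in $C^2$.

While $T_n$ is simple and in $(0,1)$, we can isolate it with a cutoff
function. Then (\ref{eq:lin}) gives, for $T_n={\rm sech}^2x_n$,
\begin{equation}
dx_n=dW_n+\Big[\coth2x_n+\tanh x_n\int_{T'\ne T_n}\frac{\varrho(dT')}{T'-T_n}\Big]d\tau ,
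\label{eq:xn}
\end{equation}
with $d[W_n,W_m]=\delta_{nm}d\tau$. For $n\le d$, the term $\coth2x_n$
and the atoms $T_1,\ldots,T_d$ give the drift in (\ref{eq:dmpk}). The
rest of $\varrho$ adds a nonpositive drift.

\subsection{Absence of collisions}
We first show that at almost every $\tau$ the positive $T_n$ are simple
and less than one. The use of symmetric functions for this purpose
follows \cite{GM}. Let $S\ge0$ be a continuous semimartingale with
$d[S]\le CS\,d\tau$ locally. Its local time at zero vanishes \cite[Lemma
IX.3.3]{RY}. By Tanaka's formula its drift vanishes at almost every time
when $S=0$.

Let $\varphi\ge0$ be a smooth cutoff function supported in $(0,1)$, and
take
\[
S=\{\varphi\}\{T^2\varphi\}-\{T\varphi\}^2=
\tfrac12\sum_{n,m}\varphi(T_n)\varphi(T_m)(T_n-T_m)^2 .
\]
The bound on the bracket holds because $S$ is locally a smooth
nonnegative function of finitely many $T_n$, so $|\nabla S|^2\le CS$.
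Suppose that the support of $\varphi$ contains a single eigenvalue $T$,
of multiplicity $d\ge2$, and that $\varphi=1$ near $T$. Then $S=0$, and
by (\ref{eq:lin}) the drift of $S$ is $2d(d^2+d-2)T^2(1-T)>0$. For an
eigenvalue of multiplicity $d\ge1$ at $T=1$ take $S=\{(1-T)\varphi\}$,
with $\varphi$ a cutoff near $1$. The drift is then $d^2+d>0$. Countably
many cutoffs cover all the cases, which proves the claim.

Now start at a deterministic time when the claim holds almost surely.
Fix a small interval that contains no eigenvalue, and stop when an
eigenvalue enters it. The $d$ eigenvalues above the interval solve
(\ref{eq:dmpk}) until they collide or reach $1$, with an additional
drift $b(\tau,x_n)$. By (\ref{eq:xn}), $b$ is odd and Lipschitz in
$x_n$, with Lipschitz constant at most $Cg$. The drift of $\log J_d$ is
\[
\frac{\Delta J_d}{2J_d}+\sum_nb(\tau,x_n)\,\partial_n\log J_d .
\]
The first term is constant, because $J_d$ is a multiple of
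$\det(\sinh2mx_n)_{m,n\le d}$. The second is locally bounded, by the
properties of $b$. As $\log J_d$ is bounded above, it cannot tend to
$-\infty$ in finite time. This is McKean's argument. Using countably
many starting times and intervals, we conclude that the positive $T_n$
are simple and less than one for all $\tau>0$.

\subsection{Comparison with finitely many channels}
The drift in (\ref{eq:dmpk}) is the gradient of a concave function on the
chamber. Its Jacobian has nonnegative entries off the diagonal, because
$|\sinh(x_n-x_m)|\le\sinh(x_n+x_m)$. The first property implies that the
distance between two solutions with the same noise does not increase.
The second gives the comparison principle for cooperative systems.

By (\ref{eq:entr}), $\tau\varrho$ converges as $\tau\to0$ to a measure
that charges every neighborhood of $1$. So $T_d(\tau)\to1$ in
probability for every $d$. On the event $T_d(\delta)>0$, compare
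$x_1,\ldots,x_d$ with the solution of (\ref{eq:dmpk}) that has the same
noise and the same value at time $\delta$. Since the additional drift is
nonpositive, the $x_n$ stay below that solution. In particular they stay
finite. Letting $\delta\to0$, we see that all $T_n$ are positive for
$\tau>0$, so (\ref{eq:xn}) defines independent Brownian motions $W_n$.
The contraction property and $|x(\delta)-x^{(d)}(\delta)|\to0$ give
\begin{equation}
T_n(\tau)\ge T_n^{(d)}(\tau)\qquad\mbox{for all }n,d\mbox{ and }\tau>0 .
\label{eq:comp}
\end{equation}

\subsection{Identification of the limit}
By (\ref{eq:AB}),
\begin{equation}
dg=-(g^2+g_2)\,d\tau+d\sm,\qquad d[\sm]=4(g_2-g_3)\,d\tau\le4g\,d\tau .
\label{eq:g}
\end{equation}
The conductance $g^{(d)}=\sum T_n^{(d)}$ satisfies the same equation,
with $g^{(d)}(0)=d$. Let $\tau'=\tau$ in the first case and
$\tau'=\tau+1/d$ in the second. In both cases $\EE g\le C/\tau'$, and
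$U=\tau'g-1$ satisfies
\[
dU=-(gU+\tau'g_2)\,d\tau+\tau'd\sm .
\]
By Young's inequality the drift of $U^{2q}$ is at most
$C_q\,g\,\tau'^{\,2q}$. Also $\EE U^{2q}\to0$ as $\tau\to0$, by
(\ref{eq:limmom}) and (\ref{eq:entr}). Hence
\begin{equation}
\EE\,|g-1/\tau|^{2q}+\EE\,\big|g^{(d)}-1/(\tau+1/d)\big|^{2q}\le C_q .
\label{eq:rigid}
\end{equation}

Let $\mathcal D=g-g^{(d)}$. By (\ref{eq:comp}),
\[
\mathcal D=\Big(g-\sum_nT_n\Big)+\sum_n\big|T_n-T_n^{(d)}\big| .
\]
By (\ref{eq:g}) and (\ref{eq:comp}), $\mathcal D$ is a nonnegative
supermartingale with drift at most $-g\mathcal D$. For
$\tau\ge d^{-1/2}$, (\ref{eq:rigid}) gives $\EE\mathcal D^2\le C$, and
therefore
\[
\partial_\tau(\tau\,\EE\mathcal D)\le-\tau\,\EE\big[(g-1/\tau)\mathcal D\big]\le C\tau .
\]
Integrating from $d^{-1/2}$ to $d^{-1/4}$, we get
$\EE\,\mathcal D(d^{-1/4})\le Cd^{-1/4}$. By the maximal inequality
$\sup_{\tau\ge d^{-1/4}}\mathcal D\to0$ in probability. Thus
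$g=\sum T_n$, and $(T_n^{(d)})$ converges to $(T_n)$ in
$C((0,\infty);\ell^1)$.

Finally, (\ref{eq:g}) and (\ref{eq:rigid}) give, for
$\widetilde g=g-1/\tau$,
\[
\widetilde g(\tau)=-\frac1{\tau^2}\int_0^\tau s^2\big(\widetilde g^{\,2}+g_2\big)ds
+\frac1{\tau^2}\int_0^\tau s^2\,d\sm(s).
\]
We have $c_2=2/3$ and $c_3=8/15$. As $\tau\to0$, the first term tends to
$-c_2/2=-1/3$ and the bracket of the second tends to $c_2-c_3=2/15$, in
$L^1$. The martingale central limit theorem gives the Gaussian limit, and
the moments converge by (\ref{eq:rigid}). $\Box$

\end{document}
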